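\documentclass[11pt]{article}

\usepackage[a4paper,margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{booktabs,tabularx,array}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{maintheorem}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sph}{\mathbb S}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\E}{\mathcal E}

\title{\bfseries $p$-harmonic functions:\\
analyticity, critical points, and polynomial solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

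\begin{document}
\maketitle

\begin{abstract}
In 1980 J.~L.~Lewis proved that a nonconstant real analytic $p$-harmonic
function in the plane, $p\ne2$, has no critical points, and he asked
whether this holds in higher dimensions. We prove that it holds in
dimension three for every $1<p<\infty$, $p\ne2$. For $p>2$ we prove it in
dimensions $n\le6$ and whenever $n\le p$. In these cases every
$p$-harmonic polynomial is affine, and the pointwise H\"older exponent of
a solution at a critical point equals its order of vanishing. In every
dimension we show that a nonaffine $p$-harmonic polynomial with $p>2$ has
degree at most $n-2$, which leaves only finitely many degrees for each
$n$. The three-dimensional proof complexifies the equation and classifies
the highest angular Fourier mode of a solution. The degree bound comes
from an integral inequality on the sphere. Consequences include
codimension bounds for the critical sets of smooth solutions and an
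obstruction to smooth approximation of monotone Sobolev functions without
increase of energy.
\end{abstract}

\section{Introduction}\label{sec1}

\subsection{Lewis's question and the regularity problem}

This paper addresses a question of J.~L.~Lewis~\cite{L1980} about real
analytic solutions of the $p$-Laplace equation near their critical points.
We settle it in dimension three for every exponent. For $p>2$ we settle it
in dimensions up to six and whenever $p\ge n$, and we reduce each remaining
dimension to finitely many degrees.

\begin{definition}\label{def1}
Let $\Omega\subset\R^n$ be open and let $1<p<\infty$. A continuous
function $u\in W^{1,p}_{\loc}(\Omega)$ is \emph{$p$-harmonic} if
\[
 \Delta_pu=\diver\bigl(|\nabla u|^{p-2}\nabla u\bigr)=0
\]
in distributions. A point $x_0$ is \emph{critical} if $\nabla u(x_0)=0$.
It is \emph{flat} if $u(x)-u(x_0)=O(|x-x_0|^N)$ for every $N$.
A \emph{form} is a nonzero homogeneous polynomial.
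\end{definition}

Critical points are well defined because solutions belong to
$C^{1,\alpha}_{\loc}$~\cite{D1983,L1983,T1984}. Where the gradient does not
vanish, the equation is elliptic with analytic coefficients, so the
solution is real analytic~\cite{M1958}. The issue is whether a critical
point necessarily destroys this regularity when $p\ne2$.

Lewis~\cite{L1980} showed that in the plane it does. The precise planar
regularity was later found by Iwaniec and Manfredi~\cite{IM1989} and
Aronsson~\cite{A1989}. This loss of smoothness is the reason for the
exceptional set in Ntalampekos's approximation theorem for monotone
Sobolev functions~\cite[Theorem~1.6]{N2020}. Zhong~\cite[Theorem~2]{Z2026}
removed the planar singularities at an arbitrarily small cost in energy.
He also extended a planar $7$-harmonic function to $\R^n$ to show that,
without such a cost, the exceptional set need not be
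discrete~\cite[Theorem~6]{Z2026}. That example rests on one explicit
singularity. Whether every critical point is singular is the following
problem from~\cite{L1980}.

\begin{question}\label{que1}
Let $n\ge3$ and $1<p<\infty$, $p\ne2$. Must a nonconstant real analytic
$p$-harmonic function on a domain in $\R^n$ have nonvanishing gradient?
\end{question}

By passing to the leading Taylor term, one sees that the answer is
affirmative exactly when there is no real $p$-harmonic form of degree
$m\ge2$ on $\R^n$. The case $m=2$ is elementary. The other results known
to us treat one degree at a time. For $1<p<\infty$, $p\ne2$,
Tkachev~\cite{T2016} proved that there is no real $p$-harmonic cubic form
in any dimension. Lewis and Vogel~\cite{LV2016} proved that there is no
such quartic form in any dimension, and no such quintic form on $\R^3$.

\subsection{Nonexistence of polynomial solutions}

\begin{maintheorem}\label{thm1}
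Let $1<p<\infty$ and $p\ne2$. There is no real $p$-harmonic form of degree
$m\ge2$ on $\R^3$.
\end{maintheorem}

The proof has three ingredients. First, the equation makes the complex
zero set of $Q=\nabla P\cdot\nabla P$ an invariant hypersurface of the
vector field $\nabla P$, in the classical sense of Darboux~\cite{D1878}.
Second, the highest Fourier mode of $P$ about any axis is again a
solution. It satisfies an ordinary differential equation, whose polynomial
solutions we determine. As a result, $P$ and $Q$ have no common nonzero
zero on the isotropic cone. Third, invariance excludes common zeros off
that cone. This contradicts B\'ezout's theorem.

For $p>2$ there is a real-variable obstruction in every dimension.

\begin{maintheorem}\label{thm2}
Let $2<p<\infty$, and let $P$ be a real $p$-harmonic form of degree $m\ge2$
on $\R^n$. Then
\[
 m\le n-2\qquad\text{and}\qquad p<n.
\]
\end{maintheorem}

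Both inequalities express that a solution with $p>2$ has to oscillate on
the unit sphere faster than its degree allows. The first uses Bochner's
formula and spherical harmonics. The second uses Bernstein's inequality at
a maximum point. Expansion at an extremum on the sphere is also a starting
point of the low-degree results~\cite{LV2016,T2016}.

Put
\begin{equation}\label{eq1}
 \kappa(p)=
 \begin{cases}
  4,&1<p<2,\\
  \max\{7,\lfloor p\rfloor+1\},&2<p<\infty.
 \end{cases}
\end{equation}
Together with the cubic and quartic results quoted above,
Theorems~\ref{thm1} and~\ref{thm2} exclude all forms of degree at least
two when $n<\kappa(p)$; see Corollary~\ref{cor1}.

\subsection{Analyticity and the scope of the results}

\begin{maintheorem}\label{thm3}
Let $1<p<\infty$, $p\ne2$, and $n<\kappa(p)$. Let $u$ be $p$-harmonic in a
domain $\Omega\subset\R^n$.
\begin{enumerate}[label=\textup{(\roman*)}]
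\item If $x_0$ is a critical point and $u(x)-\Pi(x)=O(|x-x_0|^a)$ for some
polynomial $\Pi$ and some $a>0$, then $u(x)-u(x_0)=O(|x-x_0|^a)$.
In particular, $u$ is not $C^\infty$ near any nonflat critical point.
\item If $u$ is nonconstant, then $u$ is real analytic in $\Omega$ if and
only if $\nabla u$ vanishes nowhere in $\Omega$.
\item If $u$ is a polynomial, then $u$ is affine.
\end{enumerate}
\end{maintheorem}

Part (ii) answers Question~\ref{que1} in the stated range. Part (i) says
that subtracting a polynomial never improves the decay at a critical
point, so the pointwise H\"older exponent there equals the order of
vanishing. It applies, for example, to the homogeneous solutions with an
isolated critical point constructed by Kauranen and
Siltakoski~\cite{KS2026}. Flat points have to be set aside because unique
continuation for the $p$-Laplace equation is open for $n\ge3$;
see~\cite{GM2014}.

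The next theorem holds without any restriction on the dimension.

\begin{maintheorem}\label{thm4}
Let $1<p<\infty$, $p\ne2$, and let $u\in C^\infty(\Omega)$ be $p$-harmonic
in an open set $\Omega\subset\R^n$. Let $Z$ be its set of nonflat critical
points.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $Z$ is contained in a countable union of smooth submanifolds of
codimension $\kappa(p)$. It is empty if $n<\kappa(p)$.
\item At each point of $Z$, the leading nonconstant Taylor form of $u$ has
a critical point in $\C^n\setminus\{0\}$.
\item If $p>2$, the degree $m$ of that form satisfies $5\le m\le n-2$.
\end{enumerate}
\end{maintheorem}

Harmonic functions behave quite differently. Their critical sets can have
codimension two, and all orders of vanishing occur.

\subsection{Answers to Question~\ref{que1}}

The table records what is proved here for $p\ne2$.

\begin{center}
\small
\renewcommand{\arraystretch}{1.15}
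\begin{tabularx}{\linewidth}{@{}>{\raggedright\arraybackslash}p{0.25\linewidth}>{\raggedright\arraybackslash}p{0.19\linewidth}>{\raggedright\arraybackslash}X@{}}
\toprule
Range & Result & Answer and scope\\
\midrule
$n=3$, $1<p<\infty$ & Theorem~\ref{thm1} & Affirmative.\\
$n\le p<\infty$ & Theorem~\ref{thm2} & Affirmative.\\
$n\le6$, $p>2$ & Corollary~\ref{cor1} &
Affirmative; \cite{T2016} is used for $n=5,6$, and \cite{LV2016} for $n=6$.\\
$n\ge7$, $2<p<n$ & Theorem~\ref{thm2} &
Only the degrees $5\le m\le n-2$ remain.\\
$n\ge4$, $1<p<2$ & Theorem~\ref{thm4} &
A counterexample must involve at least four variables and have a
complex singular point.\\
\bottomrule
\end{tabularx}
\end{center}

We do not settle Question~\ref{que1} in the last two ranges.
Remarks~\ref{rem1} and~\ref{rem2} indicate where the two methods stop.

\subsection{Organization of the proof}

Section~\ref{sec2} reduces the problem to a polynomial identity and studies
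its irreducible factors. Sections~\ref{sec3} and~\ref{sec4} prove
Theorem~\ref{thm1}. Section~\ref{sec5} proves Theorem~\ref{thm2} and is
independent of those two sections. Section~\ref{sec6} deduces
Theorems~\ref{thm3} and~\ref{thm4}, and Section~\ref{sec7} returns to the
approximation problem.

\section{Tangent polynomials and the algebraic equation}\label{sec2}

From now on $1<p<\infty$ and $p\ne2$. We write
\[
 s=\frac{p-2}2,\qquad\text{so that}\qquad s>-\tfrac12,\quad s\ne0.
\]
The dot product is extended to $\C^n$ bilinearly, without conjugation. For
complex polynomials put $\Gamma(f,h)=\nabla f\cdot\nabla h$ and
\begin{equation}\label{eq2}
 \E(P)=Q\,\Delta P+s\,\Gamma(P,Q),\qquad Q=\Gamma(P,P).
\end{equation}

\begin{lemma}\label{lem1}
Let $P$ be a real form of degree $m\ge1$ on $\R^n$. Suppose that either
\begin{enumerate}[label=\textup{(\alph*)}]
\item $u(x_0+x)-u(x_0)=P(x)+o(|x|^m)$ as $x\to0$, for a function $u$ which
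is $p$-harmonic near $x_0$; or
\item $P$ is the part of highest degree of a $p$-harmonic polynomial $u$.
\end{enumerate}
Then $P$ is $p$-harmonic in $\R^n$. Every $p$-harmonic form satisfies
$\E(P)=0$.
\end{lemma}

\begin{proof}
In case (b) take $x_0=0$. The functions
$\varepsilon^{-m}(u(x_0+\varepsilon x)-u(x_0))$ are $p$-harmonic. They
converge locally uniformly to $P$, as $\varepsilon\to0$ in case (a) and as
$\varepsilon\to\infty$ in case (b). The interior estimates
of~\cite{D1983,T1984} bound the local $C^{1,\alpha}$ norm of a solution in
terms of its supremum on a larger ball. Thus the convergence holds in
$C^1_{\loc}$, and the weak equation passes to the limit.

On the nonempty open set $\{Q>0\}$ one has $\Delta_pP=Q^{s-1}\E(P)$. Hence
the polynomial $\E(P)$ vanishes identically.
\end{proof}

\begin{lemma}\label{lem2}
Let $P$ be a nonconstant complex polynomial with $\E(P)=0$, and let $q$ be
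an irreducible polynomial.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $Q\ne0$ and $q\mid Q$, then $q\mid\Gamma(P,q)$.
\item If $q\nmid\Gamma(q,q)$, then $q^2\nmid P$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), write $Q=q^aR$ with $a\ge1$ and $q\nmid R$. Since $s\ne0$, the
equation shows that $q^a$ divides $\Gamma(P,Q)$. On the other hand,
\[
 \Gamma(P,Q)\equiv a\,q^{a-1}R\,\Gamma(P,q)\pmod{q^a}.
\]
This proves (i).

For (ii), suppose that $P=q^aR$ with $a\ge2$ and $q\nmid R$, and put
$N=\Gamma(q,q)$. Then
\begin{align*}
 Q&\equiv a^2q^{2a-2}R^2N &&\pmod{q^{2a-1}},\\
 \Delta P&\equiv a(a-1)q^{a-2}RN &&\pmod{q^{a-1}},\\
 \Gamma(P,Q)&\equiv 2a^3(a-1)q^{3a-4}R^3N^2 &&\pmod{q^{3a-3}}.
\end{align*}
Thus $\E(P)=0$ implies that $q$ divides $a^3(a-1)(1+2s)R^3N^2$. This is
impossible because $1+2s>0$.
\end{proof}

\section{Solutions of pure weight in three variables}\label{sec3}

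In this section and the next, $n=3$. We use the coordinates
\[
 z=x_1+ix_2,\qquad w=x_1-ix_2,\qquad y=x_3
\]
on $\C^3$. In these coordinates
\begin{equation}\label{eq3}
 \Gamma(f,h)=2f_zh_w+2f_wh_z+f_yh_y,\qquad
 \Delta f=4f_{zw}+f_{yy}.
\end{equation}
The \emph{weight} of the monomial $z^aw^by^c$ is $a-b$. It is the Fourier
frequency under rotations about the $x_3$-axis. By \eqref{eq3}, $\Delta$
preserves weights and $\Gamma$ adds them.

\begin{proposition}\label{prop1}
Let $F$ be a complex form of degree $m$ in three variables, all of whose
monomials have the same weight $\ell\ge0$. If $\E(F)=0$, then
$\ell\ge m-1$.
\end{proposition}

We argue by contradiction. For the rest of the section assume that
$j:=m-\ell\ge2$. Several cases below lead to a relation
\begin{equation}\label{eq4}
 \alpha+s\beta=0\qquad\text{with}\qquad 0<\beta<2\alpha.
\end{equation}
Such a relation gives $s<-1/2$ and is therefore impossible.

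\subsection{Reduction to one variable}

The monomials of degree $m$ and weight $\ell$ are
$z^\ell(zw)^by^{j-2b}$, where $0\le b\le j/2$. Hence
\[
 F=z^\ell y^jf(t),\qquad t=\frac{zw}{y^2},
\]
for a nonzero polynomial $f$ of degree at most $j/2$. Differentiation gives
\[
 F_z=z^{\ell-1}y^j(\ell f+tf'),\qquad
 F_w=z^{\ell+1}y^{j-2}f',\qquad
 F_y=z^\ell y^{j-1}(jf-2tf').
\]
Define four polynomials in $t$ by
\begin{equation}\label{eq5}
\begin{aligned}
 \Psi&=4f'(\ell f+tf')+(jf-2tf')^2,\\
 D&=4t(1+t)f''+\bigl(4\ell+4-(4j-6)t\bigr)f'+j(j-1)f,\\
 B&=4\ell f'+2(j-1)(jf-2tf'),\\
 k&=(\ell-jt)f+2t(1+t)f'.
\end{aligned}
\end{equation}
With $M=z^{2\ell}y^{2j-2}$, formula \eqref{eq3} yields
\begin{gather*}
 \Gamma(F,F)=M\Psi,\qquad \Delta F=z^\ell y^{j-2}D,\\
 \Gamma(F,M)=z^\ell y^{j-2}MB,\qquad \Gamma(F,t)=2z^\ell y^{j-2}k.
\end{gather*}
Thus $\E(F)=0$ is the ordinary differential equation
\begin{equation}\label{eq6}
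 D\Psi+s\,(B\Psi+2k\Psi')=0.
\end{equation}
Expanding the first line of \eqref{eq5} gives
\begin{equation}\label{eq7}
 \Psi=j^2f^2+4(\ell-jt)ff'+4t(1+t)(f')^2.
\end{equation}
Comparing with $k^2$ and using $j^2+2\ell j=m^2-\ell^2>0$, we obtain
\begin{equation}\label{eq8}
 t(1+t)\Psi=k^2+(m^2-\ell^2)(t-t_0)f^2,
 \qquad t_0=\frac{\ell^2}{m^2-\ell^2}\ge0.
\end{equation}

\begin{lemma}\label{lem3}
One has $\deg f=\lfloor j/2\rfloor$ and $\deg\Psi=j-1$.
\end{lemma}

\begin{proof}
Put $e=\deg f$. The exact power of $y$ dividing $F$ is $j-2e$. Since
$\Gamma(y,y)=1$, Lemma~\ref{lem2}(ii) gives $j-2e\le1$. Hence
$e=\lfloor j/2\rfloor\ge1$. Normalize $f$ to be monic.

The first summand of $\Psi$ in \eqref{eq5} has degree $2e-1$, with leading
coefficient $4e(\ell+e)\ne0$. If $j=2e$, the second summand has degree at
most $2e-2$. If $j=2e+1$, it is monic of degree $2e$. In both cases
$\deg\Psi=j-1$.
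\end{proof}

In particular $\Psi\ne0$, and \eqref{eq6} can be written as
\begin{equation}\label{eq9}
 D+s\Bigl(B+2k\,\frac{\Psi'}{\Psi}\Bigr)=0.
\end{equation}

\begin{lemma}\label{lem4}
The polynomial $f$ does not vanish at $0$ or at $-1$, and all its roots are
simple.
\end{lemma}

\begin{proof}
Suppose first that $f$ has a root of order $b\ge1$ at $0$. After scaling,
$f=t^b+O(t^{b+1})$. By \eqref{eq7}, the coefficient of $t^{2b-1}$ in
$\Psi$ is $4b(b+\ell)\ne0$, so $\Psi$ vanishes to order exactly $2b-1$.
Moreover,
\[
 D=4b(b+\ell)t^{b-1}+O(t^b),\quad
 B=4\ell b\,t^{b-1}+O(t^b),\quad
 k=(\ell+2b)t^b+O(t^{b+1}).
\]
The coefficient of $t^{b-1}$ in \eqref{eq9} gives \eqref{eq4} with
\[
 \alpha=4b(b+\ell),\qquad
 \beta=4\ell b+2(\ell+2b)(2b-1)=8b(b+\ell)-2\ell-4b.
\]

Next put $v=1+t$ and suppose that $f=v^b+O(v^{b+1})$, where
$1\le b\le j/2\le m/2$. By \eqref{eq7}, the coefficient of $v^{2b-1}$ in
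$\Psi$ is $4b(m-b)\ne0$, so the order of vanishing is again $2b-1$. Now
\begin{gather*}
 D=\bigl(4b(m-b)+2b\bigr)v^{b-1}+O(v^b),\qquad
 B=4b(m-1)v^{b-1}+O(v^b),\\
 k=(m-2b)v^b+O(v^{b+1}).
\end{gather*}
The coefficient of $v^{b-1}$ in \eqref{eq9} gives \eqref{eq4} with
\[
 \alpha=4b(m-b)+2b,\qquad
 \beta=4b(m-1)+2(m-2b)(2b-1)=8b(m-b)-2m.
\]
In both cases the first expression for $\beta$ shows that $\beta>0$, and
the second shows that $\beta<2\alpha$. Both cases are thus excluded.

Finally, let $\tau\notin\{0,-1\}$ be a multiple root of $f$. Then $F$ is
divisible by the square of the irreducible quadric $q=zw-\tau y^2$. But
\[
 \Gamma(q,q)=4zw+4\tau^2y^2\equiv4\tau(1+\tau)y^2\pmod q,
\]
so $q\nmid\Gamma(q,q)$. This contradicts Lemma~\ref{lem2}(ii).
\end{proof}

\subsection{Completion of the classification}

\begin{proof}[Proof of Proposition~\ref{prop1}]
Since $\deg\Psi=j-1\ge1$, the polynomial $\Psi$ has a root. Let $\tau$ be
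any root. Then $\Psi'/\Psi$ has a pole at $\tau$, so \eqref{eq9} and
$s\ne0$ give $k(\tau)=0$.

If $f(\tau)=0$, then $\tau\notin\{0,-1\}$ by Lemma~\ref{lem4}, and the
definition of $k$ gives $f'(\tau)=0$. The same lemma excludes this. Hence
$f(\tau)\ne0$, and \eqref{eq8} forces $\tau=t_0$.

As $k(t_0)=0$ and $f(t_0)\ne0$, the right-hand side of \eqref{eq8} has a
simple zero at $t_0$. Therefore $t_0$ is a simple root of $\Psi$, and
$t_0\ne0$. We have shown that $\Psi$ has exactly one root, counted with
multiplicity. Consequently $j=2$ and $\ell\ge1$.

We may now write $f=t+a$. Then
\[
 t_0=\frac{\ell^2}{4\ell+4},\qquad k=\ell a+(\ell+2-2a)t.
\]
The condition $k(t_0)=0$ gives $a=-\ell/2$. It follows that
\[
 k=2(\ell+1)(t-t_0),\qquad \frac{\Psi'}{\Psi}=\frac1{t-t_0},\qquad
 D=3\ell+4,\qquad B=2\ell.
\]
Equation \eqref{eq9} becomes \eqref{eq4} with $\alpha=3\ell+4$ and
$\beta=6\ell+4$. This contradiction completes the proof.
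\end{proof}

\begin{remark}\label{rem1}
Proposition~\ref{prop1} is specific to three variables. On $\C^n$ put
$y=(x_3,\ldots,x_n)$ and
\[
 F=z^\ell\Bigl(zw-\frac\ell2\,y\cdot y\Bigr).
\]
Then $Q=z^{2\ell}\bigl(4(\ell+1)zw-\ell^2y\cdot y\bigr)$, and
\[
 \Delta F=\bigl(4-\ell(n-6)\bigr)z^\ell,\qquad
 \Gamma(F,Q)=(6\ell+4)z^\ell Q.
\]
Thus $\E(F)=0$ for $s=(\ell(n-6)-4)/(6\ell+4)$, and this number exceeds
$-1/2$ as soon as $\ell(n-3)>2$. For $\ell\ge1$ these forms are not real,
so they are not counterexamples to Question~\ref{que1}.
\end{remark}

\section{Proof of the three-dimensional theorem}\label{sec4}

Suppose that $P$ is a real $p$-harmonic form of degree $m\ge2$ on $\R^3$.
Then $\E(P)=0$, and $Q$ is a form of degree $2m-2\ge2$. We regard $P$ and
$Q$ as polynomials on $\C^3$ and show that they have no common zero other
than the origin.

\begin{lemma}\label{lem5}
If $\xi\in\C^3\setminus\{0\}$ and $\xi\cdot\xi=0$, then $P(\xi)\ne0$ or
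$Q(\xi)\ne0$.
\end{lemma}

\begin{proof}
The real and imaginary parts of $\xi$ are orthogonal and have equal length.
The equation is invariant under real orthogonal transformations, so we may
assume that $\xi$ is a multiple of $(1,-i,0)$. After scaling, $\xi$ has
coordinates $(z,w,y)=(1,0,0)$. Thus $P(\xi)$ is the coefficient of $z^m$ in
$P$, and $Q(\xi)$ is the coefficient of $z^{2m-2}$ in $Q$.

Let $\ell$ be the largest weight occurring in $P$, and let $F$ be the part
of $P$ of weight $\ell$. Because $P$ is real, the coefficients of
$z^aw^by^c$ and $z^bw^ay^c$ are complex conjugates. Hence $\ell\ge0$. The
part of $\E(P)$ of weight $3\ell$ is $\E(F)$, so $\E(F)=0$.
Proposition~\ref{prop1} gives $\ell\ge m-1$.

If $\ell=m$, then $F=cz^m$ with $c\ne0$, and $P(\xi)=c$. If $\ell=m-1$,
then $F=cz^{m-1}y$ with $c\ne0$. In this case the part of $Q$ of weight
$2m-2$ is $\Gamma(F,F)=c^2z^{2m-2}$, and $Q(\xi)=c^2$.
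\end{proof}

\begin{lemma}\label{lem6}
If $\xi\in\C^3$ and $\xi\cdot\xi\ne0$, then $P(\xi)\ne0$ or $Q(\xi)\ne0$.
\end{lemma}

\begin{proof}
Suppose that $P(\xi)=Q(\xi)=0$. Choose an irreducible factor $q$ of $Q$
with $q(\xi)=0$. It is a form, and it defines an irreducible curve $C$ in
the complex projective plane. By B\'ezout's theorem, $C$ meets the conic
$\{x\cdot x=0\}$. At a point of intersection $P\ne0$, by
Lemma~\ref{lem5}. Hence $P$ has only finitely many zeros on $C$.

Choose a nonconstant holomorphic parametrization of a branch of $C$ at
$[\xi]$; see~\cite{BK1986}. Lift it to a map $\gamma$ from a small disk
about $0$ into $\C^3$. Since $\xi\cdot\xi\ne0$, we may divide by a
holomorphic square root of $\gamma\cdot\gamma$ and arrange that
\[
 \gamma\cdot\gamma=1,\qquad \gamma\cdot\gamma'=0.
\]
The holomorphic function $h=P\circ\gamma$ vanishes at $0$ but not
identically.

The curve $C$ has finitely many singular points. Thus for small
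$\zeta\ne0$ we have $\nabla q(\gamma(\zeta))\ne0$ and $\gamma'(\zeta)\ne0$.
At such a parameter the vectors $\gamma$ and $\gamma'$ are linearly
independent, and they span the plane $\{v:\nabla q(\gamma)\cdot v=0\}$. By
Lemma~\ref{lem2}(i), the vector $V=\nabla P(\gamma)$ lies in this plane.
Euler's identity gives $V\cdot\gamma=mh$, so
\[
 V=mh\,\gamma+\lambda\gamma'
\]
for some number $\lambda$ depending on $\zeta$. Put
$g=\gamma'\cdot\gamma'$. Then
\[
 h'=V\cdot\gamma'=\lambda g,\qquad
 0=Q(\gamma)=V\cdot V=m^2h^2+\lambda^2g.
\]
Eliminating $\lambda$ yields
\[
 (h')^2=-m^2g\,h^2.
\]
Since $g$ is holomorphic at $0$, the quotient $h'/h$ is bounded near $0$.
This is impossible at an isolated zero of a holomorphic function.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Two forms of positive degree in three variables have a common zero in
$\C^3\setminus\{0\}$, by B\'ezout's theorem. Lemmas~\ref{lem5}
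and~\ref{lem6} show that $P$ and $Q$ have none. Hence $P$ does not exist.
\end{proof}

\section{Bounds on the degree and the exponent}\label{sec5}

In this section $p>2$, and $P$ is a real $p$-harmonic form of degree
$m\ge2$ on $\R^n$. A solution remains a solution when unused variables are
added. Theorem~\ref{thm2} for $n=3$ says that $P$ does not exist, and this
covers $n\le2$ as well. We therefore assume $n\ge3$ and put
\[
 d=n-1,\qquad \mu=m(m-1),\qquad c=1-\frac1d.
\]
All integrals are over the unit sphere $\Sph^d$. Its gradient, Hessian and
Laplacian are denoted by $\nabla_S$, $\nabla_S^2$ and $\Delta_S$.

\subsection{Two spectral inequalities}

At $x\in\Sph^d$, let $A$ be the restriction of the quadratic form $D^2P(x)$
to the tangent space. Homogeneity gives
\begin{equation}\label{eq10}
\begin{gathered}
 \nabla P=mP\,x+\nabla_SP,\qquad D^2P\,x=(m-1)\nabla P,\\
 A=\nabla_S^2P+mP\,I,\qquad \tr A=\Delta P-\mu P.
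\end{gathered}
\end{equation}
Let $A_0$ be the trace-free part of $A$, and let $|A_0|$ be its
Hilbert--Schmidt norm.

\begin{lemma}\label{lem7}
Every real form $P$ of degree $m$ satisfies
\begin{align}
 \int P\,\Delta P&\ge0,\label{eq11}\\
 \int|A_0|^2&\le c\mu(m+d-1)(m+d)\int P^2.\label{eq12}
\end{align}
\end{lemma}

\begin{proof}
On the sphere, $P=\sum_{i=0}^mH_i$, where the $H_i$ are orthogonal
spherical harmonics with $-\Delta_SH_i=\Lambda_iH_i$ and
$\Lambda_i=i(i+d-1)$; see~\cite[Chapter~IV]{SW1971}. Since
$\Delta P=\Delta_SP+\Lambda_mP$ on the sphere,
\[
 \int P\,\Delta P=\sum_i(\Lambda_m-\Lambda_i)\int H_i^2\ge0.
\]
By \eqref{eq10}, $A_0$ is the trace-free part of $\nabla_S^2P$. The
integrated Bochner formula on $\Sph^d$ reads
$\int|\nabla_S^2P|^2=\int(\Delta_SP)^2-(d-1)\int|\nabla_SP|^2$. Hence
\[
 \int|A_0|^2=c\int(\Delta_SP)^2-(d-1)\int|\nabla_SP|^2
 =c\sum_i\Lambda_i(\Lambda_i-d)\int H_i^2.
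\]
The product $\Lambda_i(\Lambda_i-d)=i(i-1)(i+d-1)(i+d)$ is nondecreasing
on the nonnegative integers. This proves \eqref{eq12}.
\end{proof}

\subsection{The degree bound}

Almost everywhere on the sphere $\nabla P\ne0$. At such points put
\[
 K=\frac{D^2P(\nabla P,\nabla P)}{|\nabla P|^2}.
\]
The equation $\E(P)=0$ then reads
\begin{equation}\label{eq13}
 \Delta P=-(p-2)K.
\end{equation}

\begin{lemma}\label{lem8}
Let $\theta=\mu(1+c)$ and $\delta=(p-2)/d$. Almost everywhere on $\Sph^d$,
\begin{equation}\label{eq14}
 (1+\delta)PK\ge Y:=\frac\theta2P^2-\frac{c}{2\theta}|A_0|^2.
\end{equation}
\end{lemma}

\begin{proof}
Write $\nabla_SP=|\nabla_SP|\,\tau$ with a unit tangent vector $\tau$,
chosen arbitrarily if $\nabla_SP=0$. Put
$\sigma=|\nabla_SP|^2/|\nabla P|^2\in[0,1]$. By \eqref{eq10},
\[
 D^2P(\nabla P,\nabla P)
 =\mu P\,m^2P^2+2\mu P\,|\nabla_SP|^2+|\nabla_SP|^2A(\tau,\tau).
\]
Since $m^2P^2=(1-\sigma)|\nabla P|^2$, this gives
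\[
 K=\mu(1+\sigma)P+\sigma A(\tau,\tau).
\]
Insert $A(\tau,\tau)=d^{-1}(\Delta P-\mu P)+A_0(\tau,\tau)$ and use
\eqref{eq13}. We obtain
\begin{equation}\label{eq15}
 (1+\delta\sigma)K=\mu(1-\sigma)P+\sigma\bigl(\theta P+A_0(\tau,\tau)\bigr).
\end{equation}

A trace-free symmetric $d\times d$ matrix satisfies
$A_0(\tau,\tau)^2\le c|A_0|^2$, because $|\tau\otimes\tau-I/d|^2=c$.
Young's inequality therefore gives
$\theta P^2+P\,A_0(\tau,\tau)\ge Y$. Multiplying \eqref{eq15} by $P$, we
find
\[
 (1+\delta\sigma)PK\ge\mu(1-\sigma)P^2+\sigma Y.
\]
Also $Y\le\mu P^2$, since $\theta\le2\mu$. As $\delta>0$, it follows that
\begin{align*}
 (1+\delta\sigma)\bigl((1+\delta)PK-Y\bigr)
 &\ge(1+\delta)\bigl(\mu(1-\sigma)P^2+\sigma Y\bigr)-(1+\delta\sigma)Y\\
 &=(1-\sigma)\bigl((1+\delta)\mu P^2-Y\bigr)\ge0.
\end{align*}
This proves \eqref{eq14}.
\end{proof}

\begin{proof}[Proof of the degree bound in Theorem~\ref{thm2}]
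Since $p>2$, formulas \eqref{eq11} and \eqref{eq13} give $\int PK\le0$.
Hence $\int Y\le0$ by Lemma~\ref{lem8}. In view of \eqref{eq12}, this
implies $\theta^2\le c^2\mu(m+d-1)(m+d)$. Equivalently,
\begin{equation}\label{eq16}
 (2d-1)^2\le(d-1)^2\,\frac{m+d-1}{m}\cdot\frac{m+d}{m-1}.
\end{equation}
Suppose that $m\ge d$. The two fractions in \eqref{eq16} are then at most
$(2d-1)/d$ and $2d/(d-1)$, respectively. The right-hand side is thus at
most $(2d-2)(2d-1)$, which is a contradiction. Hence $m\le d-1=n-2$.
\end{proof}

\begin{remark}\label{rem2}
For $p<2$, formulas \eqref{eq11} and \eqref{eq13} give $\int PK\ge0$, so a
positive lower bound for this integral is no obstruction. For $m\le n-2$,
inequality \eqref{eq16} holds, and the argument again gives no
contradiction.
\end{remark}

\subsection{The exponent bound}

We use Bernstein's inequality in the following form. A real trigonometric
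polynomial $T$ of degree at most $m$ satisfies
$\|T'\|_\infty\le m\|T\|_\infty$, and equality holds only for
$T(\varphi)=a\cos(m\varphi+b)$; see~\cite[Chapter~X, \S3]{Zy2002}.

\begin{proof}[Proof of the exponent bound in Theorem~\ref{thm2}]
Multiply $P$ by a real constant so that $\max_{\Sph^d}|P|=P(x_0)=1$ at some
point $x_0\in\Sph^d$. There $\nabla P=mx_0$ and $K=\mu$. By \eqref{eq10}
and \eqref{eq13},
\begin{equation}\label{eq17}
 \tr A(x_0)=-(p-1)\mu.
\end{equation}
For a unit vector $\tau\perp x_0$, put
$T_\tau(\varphi)=P(x_0\cos\varphi+\tau\sin\varphi)$. Two applications of
Bernstein's inequality give
\[
 A(\tau,\tau)-m=T_\tau''(0)\ge-m^2,
 \qquad\text{that is,}\qquad A(\tau,\tau)\ge-\mu.
\]
Together with \eqref{eq17}, this yields $p-1\le d$, or $p\le n$.

Suppose that $p=n$. Then $T_\tau''(0)=-m^2$ for every $\tau$, so
$\|T_\tau'\|_\infty=m$. Since $T_\tau(0)=1$, the equality case gives
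$T_\tau(\varphi)=\cos m\varphi$. Thus on the sphere $P$ is the cosine of
$m$ times the distance to $x_0$. It follows that
$Q=m^2P^2+|\nabla_SP|^2=m^2$ on the sphere, and hence $Q=m^2|x|^{2m-2}$.
The equation $\E(P)=0$ now reduces to $\Delta P=-(p-2)\mu P$ on the sphere.
This contradicts \eqref{eq11}. Therefore $p<n$.
\end{proof}

\section{Pointwise regularity and critical sets}\label{sec6}

We return to general $p\ne2$ and first combine the preceding results with
the known low-degree cases.

\begin{corollary}\label{cor1}
A real $p$-harmonic form of degree $m\ge2$ on $\R^n$ must satisfy $m\ge5$
and $n\ge\kappa(p)$.
\end{corollary}

\begin{proof}
A quadratic form can be written as $\sum_i\lambda_ix_i^2$ in orthonormal
coordinates. Evaluating the equation at the $i$th basis vector gives
$\sum_k\lambda_k+(p-2)\lambda_i=0$ whenever $\lambda_i\ne0$. All nonzero
$\lambda_i$ are therefore equal, and their number is $2-p<1$. This is
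impossible. The degrees $3$ and $4$ are excluded by the theorems of
Tkachev~\cite{T2016} and Lewis and Vogel~\cite{LV2016} stated after
Question~\ref{que1}. Thus $m\ge5$.

Theorem~\ref{thm1} gives $n\ge4$, since unused variables may be added. If
$p>2$, Theorem~\ref{thm2} gives $n\ge m+2\ge7$ and $n>p$. By \eqref{eq1},
this means $n\ge\kappa(p)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
For (i), translate so that $x_0=0$. Terms of $\Pi$ of degree at least $a$
can be absorbed in the error, so assume that there are none. Clearly
$\Pi(0)=u(0)$. Suppose that $\Pi$ is nonconstant, and let $P$ be its
nonconstant homogeneous part of lowest degree $m<a$. Then
$u(x)-u(0)=P(x)+o(|x|^m)$, and $m\ge2$ because $\nabla u(0)=0$. By
Lemma~\ref{lem1}, $P$ is $p$-harmonic. This contradicts
Corollary~\ref{cor1}. Hence $\Pi$ is constant, which proves the estimate.
If $u$ is smooth near $0$, apply the estimate to its Taylor polynomials of
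all orders to see that $0$ is flat.

For (ii), an analytic solution with a critical point is flat there by (i),
and so it is constant on the domain $\Omega$. Conversely, a solution
without critical points is analytic by elliptic regularity~\cite{M1958}.

For (iii), the homogeneous part of highest degree of a nonconstant
$p$-harmonic polynomial is $p$-harmonic by Lemma~\ref{lem1}. Its degree is
one by Corollary~\ref{cor1}.
\end{proof}

\begin{remark}\label{rem3}
Theorem~\ref{thm3}(i) also holds on a smooth Riemannian manifold of
dimension $n<\kappa(p)$, in any smooth chart. After a linear change of
coordinates the metric is Euclidean at $x_0$, and its rescalings converge
smoothly to the Euclidean metric. The estimates of~\cite{D1983,T1984} are
uniform for these metrics, so the proof of Lemma~\ref{lem1}(a) is
unchanged. Part (ii) follows in the same way for real analytic metrics.
\end{remark}

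The next statement needs no restriction on $n$ or on the degree.

\begin{proposition}\label{prop2}
Every real $p$-harmonic form $P$ of degree $m\ge2$ on $\R^n$ has a critical
point in $\C^n\setminus\{0\}$.
\end{proposition}

\begin{proof}
Otherwise the partial derivatives $P_1,\ldots,P_n$ have only the origin as
a common complex zero. They then form a regular sequence in
$\C[x_1,\ldots,x_n]$, generating an ideal $J$. Put $K=-\Delta P/(p-2)$. The
equation $\E(P)=0$ is the relation
\[
 \sum_{i,k}\bigl(P_{ik}-K\delta_{ik}\bigr)P_iP_k=0.
\]
A regular sequence is quasi-regular~\cite[Theorem~16.2]{M1986}. This means
that every homogeneous polynomial relation among its members has all its
coefficients in the ideal they generate. Thus $P_{ik}-K\delta_{ik}\in J$.
These polynomials are homogeneous of degree $m-2$, while $J$ is generated
in degree $m-1$. Hence $D^2P=KI$. Taking the trace gives $(n+p-2)K=0$, so
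$D^2P=0$. This is impossible for $m\ge2$.
\end{proof}

Part (i) of Theorem~\ref{thm4} uses the usual stratification of a critical
set by its leading polynomials; compare Han~\cite{H1994}.

\begin{proof}[Proof of Theorem~\ref{thm4}]
For $m\ge2$, let $Z_m$ be the set where all derivatives of $u$ of orders
$1,\ldots,m-1$ vanish and $D^mu\ne0$. Then $Z=\bigcup_mZ_m$. Fix
$x_0\in Z_m$, and let $P$ be the Taylor form of degree $m$ at $x_0$. It is
$p$-harmonic by Lemma~\ref{lem1}. Proposition~\ref{prop2} gives (ii), and
Theorem~\ref{thm2} and Corollary~\ref{cor1} give (iii).

The derivatives $\partial^\alpha P$ with $|\alpha|=m-1$ are linear
functions. Let $N\subset\R^n$ be their common kernel. If $v\in N$, all
derivatives of order $m-1$ of $\partial_vP$ vanish, and hence
$\partial_vP=0$. Thus $P$ is a $p$-harmonic form on $N^\perp$.
Corollary~\ref{cor1} gives $\dim N^\perp\ge\kappa(p)$.

Consequently $\kappa(p)$ of the functions $\partial^\alpha u$,
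$|\alpha|=m-1$, have linearly independent differentials at $x_0$. Near
$x_0$ their common zero set is a smooth submanifold of codimension
$\kappa(p)$, and it contains the nearby points of $Z_m$. Countably many
such neighborhoods cover $Z_m$. This proves (i).
\end{proof}

\section{Consequences in a fixed boundary class}\label{sec7}

By the maximum principle, $p$-harmonic functions are monotone in the sense
of Lebesgue. They are therefore among the functions approximated
in~\cite{N2020,Z2026}, where the Sobolev boundary values are kept fixed and
the energy may not increase. The obstruction of~\cite[Theorem~6]{Z2026}
comes from a particular example with $p=7$. In the range of
Theorem~\ref{thm3} it is present at every nonflat critical point.

\begin{corollary}\label{cor2}
Let $p\ne2$ and $n<\kappa(p)$, let $\Omega\subset\R^n$ be a bounded domain,
and let $u\in W^{1,p}(\Omega)$ be nonconstant and $p$-harmonic. Consider
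the functions $v$ with
\begin{equation}\label{eq18}
 v-u\in W^{1,p}_0(\Omega),\qquad
 \int_\Omega|\nabla v|^p\,dx\le\int_\Omega|\nabla u|^p\,dx.
\end{equation}
No such $v$ is $C^\infty$ near a nonflat critical point of $u$. A real
analytic $v$ satisfying \eqref{eq18} exists if and only if $u$ has no
critical point.
\end{corollary}

\begin{proof}
The $p$-energy is strictly convex, and $u$ minimizes it in its boundary
class. Hence \eqref{eq18} forces $v=u$ almost everywhere. A representative
of $v$ which is continuous on an open set agrees with $u$ there. Both
assertions now follow from Theorem~\ref{thm3}.
\end{proof}

Symmetry alone can force a critical point, and hence a failure of
analyticity.

\begin{corollary}\label{cor3}
Let $p\ne2$ and $n<\kappa(p)$, and let $\Omega\subset\R^n$ be a bounded
domain with $0\in\Omega=-\Omega$. Let $g\in W^{1,p}(\Omega)$ be even, and
let $u$ be the $p$-harmonic function with $u-g\in W^{1,p}_0(\Omega)$. Then
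$u$ is either constant or not real analytic in $\Omega$.
\end{corollary}

\begin{proof}
Uniqueness for the Dirichlet problem shows that $u$ is even. Thus
$\nabla u(0)=0$, and Theorem~\ref{thm3}(ii) applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A1989} G.~Aronsson, Representation of a $p$-harmonic function near
a critical point in the plane, \emph{Manuscripta Math.} \textbf{66} (1989),
73--95.

\bibitem{BK1986} E.~Brieskorn and H.~Kn\"orrer, \emph{Plane Algebraic
Curves}, Birkh\"auser, Basel, 1986.

\bibitem{D1878} G.~Darboux, M\'emoire sur les \'equations diff\'erentielles
alg\'ebriques du premier ordre et du premier degr\'e, \emph{Bull. Sci. Math.
Astron.} (2) \textbf{2} (1878).

\bibitem{D1983} E.~DiBenedetto, $C^{1+\alpha}$ local regularity of weak
solutions of degenerate elliptic equations, \emph{Nonlinear Anal.}
\textbf{7} (1983), 827--850.

\bibitem{GM2014} S.~Granlund and N.~Marola, On the problem of unique
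continuation for the $p$-Laplace equation, \emph{Nonlinear Anal.}
\textbf{101} (2014), 89--97.

\bibitem{H1994} Q.~Han, Singular sets of solutions to elliptic equations,
\emph{Indiana Univ. Math. J.} \textbf{43} (1994), 983--1002.

\bibitem{IM1989} T.~Iwaniec and J.~J.~Manfredi, Regularity of $p$-harmonic
functions on the plane, \emph{Rev. Mat. Iberoamericana} \textbf{5} (1989),
1--19.

\bibitem{KS2026} E.~Kauranen and J.~Siltakoski, Entire $p$-harmonic
functions with an isolated critical point and failure of $C^1$-regularity
of the natural gradient, preprint, 2026, arXiv:2609.29122.

\bibitem{L1980} J.~L.~Lewis, Smoothness of certain degenerate elliptic
equations, \emph{Proc. Amer. Math. Soc.} \textbf{80} (1980), 259--265.

\bibitem{L1983} J.~L.~Lewis, Regularity of the derivatives of solutions to
certain degenerate elliptic equations, \emph{Indiana Univ. Math. J.}
\textbf{32} (1983), 849--858.

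\bibitem{LV2016} J.~L.~Lewis and A.~Vogel, On $p$ Laplace polynomial
solutions, \emph{J. Anal.} \textbf{24} (2016), 143--166.

\bibitem{M1986} H.~Matsumura, \emph{Commutative Ring Theory}, Cambridge
University Press, Cambridge, 1986.

\bibitem{M1958} C.~B.~Morrey, Jr., On the analyticity of the solutions of
analytic non-linear elliptic systems of partial differential equations.~I,
\emph{Amer. J. Math.} \textbf{80} (1958), 198--218.

\bibitem{N2020} D.~Ntalampekos, Monotone Sobolev functions in planar
domains: level sets and smooth approximation, \emph{Arch. Ration. Mech.
Anal.} \textbf{238} (2020), 1199--1230.

\bibitem{SW1971} E.~M.~Stein and G.~Weiss, \emph{Introduction to Fourier
Analysis on Euclidean Spaces}, Princeton University Press, Princeton, 1971.

\bibitem{T2016} V.~G.~Tkachev, On the non-vanishing property for real
analytic solutions of the $p$-Laplace equation, \emph{Proc. Amer. Math.
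Soc.} \textbf{144} (2016), 2375--2382.

\bibitem{T1984} P.~Tolksdorf, Regularity for a more general class of
quasilinear elliptic equations, \emph{J. Differential Equations}
\textbf{51} (1984), 126--150.

\bibitem{Z2026} D.~Zhong, Monotone Sobolev functions: approximation,
critical points, and level sets, preprint, 2026, arXiv:2609.34295.

\bibitem{Zy2002} A.~Zygmund, \emph{Trigonometric Series}, 3rd ed.,
Cambridge University Press, Cambridge, 2002.

\end{thebibliography}

\end{document}
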